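\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LieA}{\mathfrak{a}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\rank}{\mathsf{r}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
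\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The isomorphism problem for Weyl chamber flows]{The isomorphism problem for Weyl chamber flows on Anosov homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a torsion-free Zariski dense Borel Anosov subgroup $\Gamma$ of a connected semisimple real algebraic group $G$, and the Bowen--Margulis--Sullivan measure on $\Gamma\backslash G$ attached to an interior direction of its limit cone. We classify the resulting actions of a maximal split torus up to measurable isomorphism. A complete invariant consists of the line spanned by the direction, together with the value and the Hessian of the growth indicator along it. Hence, up to a linear change of coordinates, there is exactly one such action in each rank, and it is the translation action on the trajectories of a random walk. The main step is an Ornstein theorem for noncompact group extensions: aperiodic H\"older cocycles over Gibbs states, with values in the product of $\R^d$ and a compact Lie group, are classified by entropy, drift and covariance.
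\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Throughout, $G$ is a connected semisimple real algebraic group and $\rank\geq 1$ is its real rank. Choose a minimal parabolic subgroup $P=MAN$, and write $a_u=\exp(u)$ for $u$ in the Lie algebra $\LieA$ of the maximal split torus $A$. Consider a torsion-free Zariski dense subgroup $\Gamma<G$ which is Anosov with respect to $P$. Its growth indicator $\psi_\Gamma$ is concave and homogeneous of degree one, and is positive and analytic in the interior of the limit cone $\mathcal L_\Gamma$. Each direction in this interior determines a Bowen--Margulis--Sullivan (BMS) measure on $\Gamma\backslash G$, invariant under $AM$ (see \cite[Sections 2 and 3]{CS23}). We always represent the direction by the vector $\sv$ with
\[
\psi_\Gamma(\sv)=1 .
\]
By Lee--Oh \cite{LO24}, the BMS measure has finitely many $A$-ergodic components, and $M$ permutes them transitively. Fix one of them, $(\Omega_0,\mathsf m)$, and let $M_\Gamma<M$ be its stabilizer. We call the $A$-action on $(\Omega_0,\mathsf m)$ the \emph{Weyl chamber flow} of $(\Gamma,\sv)$.

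For $\rank=1$ the measure is finite and the flow is mixing. Much more is true: the flow is Bernoulli, so its entropy determines it completely \cite{Orn73,OW73,Rat74,Rud78}. For $\rank\geq2$ the measure is infinite. Chow--Sarkar \cite{CS23} proved the analogue of mixing: correlations along $a_{t\sv+\sqrt t u}$ are asymptotic to $t^{-(\rank-1)/2}$ times a Gaussian function of the transverse vector $u$. Our aim is the analogue of the Bernoulli theorem, that is, a classification in the following sense.

\begin{definition}[Isomorphism]
Let $\sT:\LieA_1\to\LieA_2$ be a linear isomorphism. Measure preserving actions of $\LieA_1$ and $\LieA_2$ are \emph{isomorphic along $\sT$} if there is a measure class preserving isomorphism $\Phi$ of the underlying spaces such that, for every $u\in\LieA_1$, we have $\Phi(xa_u)=\Phi(x)a_{\sT u}$ almost everywhere. We omit $\sT$ when it is the identity.
\end{definition}

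For ergodic actions, such a map preserves the measure up to a constant factor.

The model for our flows is elementary. Let $\nu$ be a finitely supported probability measure on $\R^\rank$ which has nonzero mean and whose support generates a dense subgroup. Consider the bi-infinite trajectories $(p_n)_{n\in\Z}$ with independent steps of law $\nu$ and with $p_0$ distributed according to Lebesgue measure, and identify trajectories which differ by a shift of the index. We call the translation action of $\R^\rank$ on this space the \emph{random walk action} of $\nu$.

\begin{theorem}\label{thm:Unique}
Let $(\Gamma_1,\sv_1)$ and $(\Gamma_2,\sv_2)$ be as above, in groups $G_1$ and $G_2$ of the same real rank $\rank$. Then their Weyl chamber flows are isomorphic along some $\sT$ with $\sT\sv_1=\sv_2$. In particular, the one-parameter diagonal flows $\{a_{t\sv_1}\}$ and $\{a_{t\sv_2}\}$ are isomorphic. Moreover, these Weyl chamber flows are isomorphic, along suitable linear maps, to every random walk action of $\R^\rank$.
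\end{theorem}

For example, a Zariski dense Hitchin subgroup of $\mathrm{SL}_3(\R)$ and a Zariski dense Schottky subgroup of $\mathrm{SL}_2(\R)\times\mathrm{SL}_2(\mathbb C)$ have the same Weyl chamber flow. Lattices in simple groups of higher rank behave in the opposite way: for the Haar measure, measurable isomorphisms of their Weyl chamber flows are algebraic \cite{KS05,EL07}.

Theorem \ref{thm:Unique} comes from a more precise result, which determines all possible maps $\sT$. By homogeneity, the Hessian $D^2\psi_\Gamma(\sv)$ is a quadratic form on $\LieA/\R\sv$.

\begin{theorem}\label{thm:Classification}
Let $\sT:\LieA_1\to\LieA_2$ be a linear isomorphism. The Weyl chamber flows of $(\Gamma_1,\sv_1)$ and $(\Gamma_2,\sv_2)$ are isomorphic along $\sT$ if and only if
\[
\sT\sv_1=\pm\sv_2\qquad\text{and}\qquad D^2\psi_{\Gamma_1}(\sv_1)=D^2\psi_{\Gamma_2}(\sv_2)\circ\sT .
\]
Moreover:
\begin{enumerate}
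\item if these conditions hold and an isomorphism of Lie groups $M_{\Gamma_1}\cong M_{\Gamma_2}$ is given, then $\Phi$ can be chosen to intertwine the actions of these groups as well;
\item the Weyl chamber flow on $\Omega_0$ is isomorphic to its quotient in $\Gamma\backslash G/M$.
\end{enumerate}
\end{theorem}

\begin{remark}
With $\sT$ the identity, the theorem shows that passing to a subgroup of finite index does not change the flow. It also shows that the linear form tangent to $\psi_\Gamma$ at $\sv$, from which the BMS measure is built, is not an invariant, since $\sT$ may be any shear along $\sv$.
\end{remark}

Most of the work goes into a theorem of abstract ergodic theory. A \emph{Gibbs walk} in $\R^d\times M$, where $M$ is any compact Lie group, is a H\"older cocycle with values in this group over a Gibbs state on a mixing subshift of finite type. Two walks are \emph{isomorphic} if some measurable isomorphism of the bases makes the cocycles measurably cohomologous. See Subsection \ref{subsec:Walks} for the precise definitions.

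\begin{theorem}\label{thm:Walks}
Two aperiodic Gibbs walks in $\R^d\times M$ are isomorphic if and only if they have the same entropy, the same drift and the same covariance.
\end{theorem}

Without a cocycle, the corresponding statement is Ornstein's theorem \cite{Orn70}, and for cocycles in a compact group it is due to Rudolph \cite{Rud78,Rud83}. In the noncompact case, Rudolph \cite{Rud88} studied cocycles which stay within a subdiffusive distance of Brownian motion. Aaronson--Keane \cite{AK94} proved that aperiodic recurrent random walks on $\Z$ satisfying a moment condition are isomorphic as infinite measure preserving transformations. Their isomorphisms are not required to commute with translations, and the variance is not an invariant for them.

Local mixing in higher rank goes back to Thirion \cite{Thi09} and Sambarino \cite{Sam15}. Since \cite{CS23}, it has been extended to other parabolic subgroups \cite{Sam24,ELO26} and to groups with cusps \cite{KOP26}, and refined to asymptotic expansions \cite{GLW,KOP26}. Burger--Landesberg--Lee--Oh \cite{BLLO23} showed that $\{a_{t\sv}\}$ is conservative and ergodic on $\Gamma\backslash G/M$ for $\rank\leq3$ and totally dissipative otherwise. Thus the assertion of Theorem \ref{thm:Unique} on one-parameter flows is of interest mainly in ranks two and three, whereas the $A$-action is conservative in every rank. We know of no earlier isomorphism theorem for these actions with $\rank\geq2$.

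\subsection*{On the proofs}
We prove Theorem \ref{thm:Walks} by the Baire category method of Burton--Rothstein (see \cite{BKS00}), applied to joinings under which the two cocycles are cohomologous. Two difficulties arise which are absent for compact groups.

First, one has to find one such joining. This requires a coupling of two walks whose distance stays tight, which is more than an almost sure invariance principle provides. We use a dyadic scheme, as Koml\'os--Major--Tusn\'ady \cite{KMT75} do. However, at each scale we make large changes on few blocks rather than small changes on all of them.

Second, one has to approximate a joining by a coding while keeping both marginals exact and the two paths together. One cannot condition on the sums of the cocycle over blocks, since such a sum may determine the block. We condition instead on noisy observations of the path. The noise is much larger than the distance between the two paths, so the same observations serve for both. It is much smaller than the diffusion within a block, so the blocks are almost conditionally independent. We measure the error by relative entropy and turn it into a coupling by Marton's argument \cite{Mar86}.

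The coding of \cite{CS23} presents a Weyl chamber flow as the action associated with a Gibbs walk. The walk carries a discrete clock which the flow does not see. We remove the dependence on this clock by building towers. Towers also remove the exceptional eigenvalues discussed in \cite[Remark 1.7]{CS23}.

\subsection*{Organization of the paper}
Section \ref{sec:Preliminaries} collects facts on Gibbs walks and relative entropy. In Section \ref{sec:Joinings} we construct joinings, and in Section \ref{sec:Codings} we approximate them by codings and prove Theorem \ref{thm:Walks}. Section \ref{sec:Mackey} classifies the actions associated with Gibbs walks. Theorems \ref{thm:Unique} and \ref{thm:Classification} are deduced in Section \ref{sec:Weyl}.

\section{Preliminaries}\label{sec:Preliminaries}
Until Section \ref{sec:Weyl}, $M$ is an arbitrary compact Lie group and $H=\R^d\times M$ with $d\geq1$. We write $H$ multiplicatively, regard $\R^d$ as a central subgroup, and denote the $\R^d$-component of $g\in H$ by $\bar g$. Let $\dist$ be the sum of the Euclidean metric and a bi-invariant, locally Riemannian metric on $M$ of diameter at most one. Put
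\[
|g|=\dist(g,e),\qquad \ell_s(g)=\log(1+|g|/s)\quad\text{for $s>0$},
\]
so that $\ell_s(gg')\leq\ell_s(g)+\ell_s(g')$. Densities on $H$ refer to the product of Lebesgue measure and the Haar probability measure. For a density $q$ on $\R^d$ we write $q_s(u)=s^{-d}q(u/s)$, and $\phi$ is the standard Gaussian density. The positive constants $C$ and $c$ depend only on the walks under consideration and may change from line to line.

\subsection{Gibbs walks}\label{subsec:Walks}
\begin{definition}[Gibbs walk]
A \emph{Gibbs walk} in $H$ is a triple $\bX=(\Sigma,\mu,f)$, where $(\Sigma,\sigma)$ is a topologically mixing two-sided subshift of finite type with more than one point, $\mu$ is the equilibrium state of a H\"older potential, and $f:\Sigma\to H$ is H\"older. Put $f_n(x)=f(x)f(\sigma x)\cdots f(\sigma^{n-1}x)$, and extend this to $n\leq0$ by the cocycle identity. The \emph{entropy}, \emph{drift} and \emph{covariance} of $\bX$ are
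\[
\sh=h_\mu(\sigma)>0,\qquad \sfb=\int\bar f\,d\mu,\qquad \sC(\xi)=\lim_{n\to\infty}\frac1n\Var\xi(\bar f_n)\quad\text{for $\xi\in(\R^d)^*$}.
\]
Walks $\bX$ and $\bX'=(\Sigma',\mu',f')$ are \emph{isomorphic} if there are an isomorphism $\Phi:(\Sigma,\mu,\sigma)\to(\Sigma',\mu',\sigma)$ and a measurable $g:\Sigma\to H$ such that $g(\sigma x)=f(x)^{-1}g(x)f'(\Phi x)$ almost everywhere.
\end{definition}

\begin{definition}[Aperiodicity]
A Gibbs walk is \emph{aperiodic} if, for every nontrivial irreducible unitary representation $\varpi$ of $H$ and every $\alpha\in\mathbb C$ with $|\alpha|=1$, the equation
\begin{equation}\label{eqn:Aperiodic}
\varpi(f(x))F(\sigma x)=\alpha F(x)
\end{equation}
has no nonzero continuous solution $F$.
\end{definition}

The covariance of an aperiodic walk is positive definite, because $\sC(\xi)=0$ forces $\xi(\bar f)$ to be cohomologous to a constant \cite[Proposition 4.12]{PP90}.

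By Sinai's lemma, we may assume that $f(x)$ depends only on $(x_n)_{n\leq1}$. Indeed, let $x^*$ agree with $x$ at times $n\leq0$ and have a future determined by $x_0$. Since the metric is bi-invariant, $u(x)=\lim_n f_n(\sigma^{-n}x^*)^{-1}f_n(\sigma^{-n}x)$ exists and is H\"older, and $u(x)f(x)u(\sigma x)^{-1}$ has the required form. We call a walk \emph{normalized} if it is aperiodic, $f$ has this form, the drift is zero and the covariance is the identity.

\subsection{Limit theorems}
Write $x^-=(x_n)_{n\leq0}\in\Sigma^-$, and let $\E_z$ be the expectation under $\mu$ conditioned on $x^-=z$. All words are admissible. For a word $a$ of length $k$, we denote by $\mu(a)$ and $\mu(a\mid z)$ the probability of $x_1\cdots x_k=a$ and its conditional version. By the Gibbs property, the functions $z\mapsto\mu(a\mid z)/\mu(a)$ are uniformly bounded and uniformly H\"older.

The next proposition is a standard application of the spectral method \cite{GH88,PP90}. We recall the argument because we need the uniformity.

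\begin{proposition}\label{pro:Limit}
Let $\bX$ be a normalized walk.
\begin{enumerate}
\item\label{itm:Tails} Each of $|\bar f_n|$ and $|\log\mu(x_1\cdots x_n)+n\sh|$ exceeds $s\geq0$ with probability at most $Ce^{-cs^2/n}$.
\item\label{itm:Coarse} If $\xi$ is an independent standard Gaussian vector, then the density of $\bar f_n+n^{1/4}\xi$ given $x^-$ is at most $\phi_{\sqrt n}+Cn^{-(d+1)/2}$.
\item\label{itm:Fine} Let $\mathcal K$ be a bounded equicontinuous family of functions on $\Sigma^-\times H$ supported in a fixed compact set. Then, uniformly in $z\in\Sigma^-$, $p\in H$ and $\Psi\in\mathcal K$,
\[
n^{d/2}\,\E_z\bigl[\Psi((\sigma^nx)^-,pf_n(x))\bigr]-\phi(\bar p/\sqrt n)\iint\Psi(x^-,g)\,d\mu(x)\,dg\longrightarrow0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The operators $\mathcal L_\varpi F(z)=\E_z[\varpi(f(x))F((\sigma x)^-)]$ have essential spectral radius less than one on H\"older functions. An eigenfunction with eigenvalue of modulus one solves \eqref{eqn:Aperiodic}, by strict convexity. So the spectral radius is less than one for nontrivial irreducible $\varpi$, locally uniformly in the character of $\R^d$. For small $t\in\R^d$, perturbation theory gives
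\begin{equation}\label{eqn:Expansion}
\E_z\bigl[e^{i\langle t,\bar f_n\rangle}F((\sigma^nx)^-)\bigr]=e^{-n(|t|^2/2+O(|t|^3))}\bigl(\mu(F)+O(|t|)\bigr)+O(e^{-cn}).
\end{equation}
The same expansion for real exponents, applied to the components of $\bar f$ and to $\log\mu(x_1\mid x^-)$, gives (\ref{itm:Tails}) by Chernoff's bound.

In (\ref{itm:Coarse}), the Fourier transforms of the density and of $\phi_{\sqrt n}$ differ by at most $Ce^{-n|t|^2/4}(n|t|^3+|t|+\sqrt n|t|^2)+Ce^{-cn}$ near zero, and by at most $2e^{-\sqrt n|t|^2/2}$ elsewhere. Integration gives the claim.

For (\ref{itm:Fine}), first take $\Psi(z,g)=\omega(\bar g)\langle\varpi(g)F(z),w\rangle$, where $\varpi$ is an irreducible representation of $M$, $F$ is H\"older, and $\omega$ is integrable with compactly supported Fourier transform. The claim then follows from Fourier inversion, the spectral bounds and \eqref{eqn:Expansion}. Now fix such a function $\omega_0$ which is strictly positive. Given $\delta>0$, the Stone--Weierstrass theorem applied to $\Psi/\omega_0$ shows that every $\Psi\in\mathcal K$ is within $\delta\omega_0$ of a finite sum of functions of the preceding form. Finitely many such sums suffice, by compactness. The case $\Psi=\omega_0$ bounds the resulting error by $C\delta$.
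\end{proof}

\subsection{Relative entropy}
We write $D(\cdot\,\|\,\cdot)$ for relative entropy, and a random variable in its first argument stands for its law. Shannon entropy and differential entropy are both denoted by $\Ent$. All measurable spaces are standard Borel. The first lemma is a conditional form of Marton's inequality \cite{Mar86}.

\begin{lemma}\label{lem:Marton}
Let $\pi$ be a probability measure on $E_1\times E_2$, with disintegration $\pi(\cdot\mid\Delta)$ over $E_1$. Let $Z=(\Delta_j,V_j)_{0\leq j<J}$ be a random sequence in $E_1\times E_2$. Then $Z$ can be coupled with variables $V_j^*$ which, given $\Delta=(\Delta_j)_j$, are independent with laws $\pi(\cdot\mid\Delta_j)$, in such a way that
\[
\E\,\#\{j:V_j\neq V_j^*\}\leq\sqrt{J\,D(Z\,\|\,\pi^J)/2}.
\]
\end{lemma}

\begin{proof}
Given $\Delta$, construct the pairs $(V_j,V_j^*)$ successively, by a maximal coupling of the law of $V_j$ given $(\Delta,V_0,\dots,V_{j-1})$ with $\pi(\cdot\mid\Delta_j)$. By the chain rule, the expected relative entropies of these $J$ pairs of laws add up to at most $D(Z\,\|\,\pi^J)$. Apply the inequalities of Pinsker and Cauchy--Schwarz.
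\end{proof}

\begin{lemma}\label{lem:Domination}
Let $(\cF_j)$ be a filtration, and let $Z_j$ and the real variable $Y_j$ be $\cF_{j+1}$-measurable for $0\leq j<J$. Suppose that probability measures $\PP$ and $\pi$ satisfy $\E_\PP[e^{-Y_j}u(Z_j)\mid\cF_j]\leq\pi(u)$ for all $j$ and all measurable $u\geq0$. Then every probability measure $\QQ$ under which the $Y_j$ are integrable satisfies
\[
D(Z_*\QQ\,\|\,\pi^J)\leq D(\QQ\,\|\,\PP)+\sum_j\E_\QQ Y_j .
\]
\end{lemma}

\begin{proof}
For a bounded measurable function $u$ of $J$ variables, successive conditioning gives $\E_\PP\exp(u(Z)-\sum_jY_j)\leq\pi^J(e^u)$. The variational formula for relative entropy then yields
\[
\E_\QQ u(Z)-\log\pi^J(e^u)\leq D(\QQ\,\|\,\PP)+\sum_j\E_\QQ Y_j .
\]
Take the supremum over $u$.
\end{proof}

\section{Joinings of Gibbs walks}\label{sec:Joinings}
In this section and the next, $\bX=(\Sigma,\mu,f)$ and $\bX'=(\Sigma',\mu',f')$ are normalized walks in $H$. Give $\cY=\Sigma\times\Sigma'\times H$ the maximum metric, and define a homeomorphism of $\cY$ by
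\[
S(x,y,g)=(\sigma x,\sigma y,f(x)^{-1}gf'(y)).
\]
For $\omega=(x,y,g)$ we write $S^t\omega=(\sigma^tx,\sigma^ty,g_t)$. Thus $g_t$ is the relative position of the two walks at time $t$. Let $\cJ_0$ be the set of $S$-invariant probability measures $\lambda$ on $\cY$ which project to $\mu$ and to $\mu'$ and satisfy $\int\ell_1(g)\,d\lambda<\infty$.

\begin{lemma}\label{lem:Averaging}
Suppose that for infinitely many $n$ we are given a random point $\omega=(x,y,g)$, depending on $n$, where $x$ has law $\mu$ and $y$ has law $\mu'$. If $\frac1n\sum_{t=0}^{n-1}\E\,\ell_1(g_t)$ is bounded, then the averages of the laws of $\omega,S\omega,\dots,S^{n-1}\omega$ have a weak limit point in $\cJ_0$.
\end{lemma}

\begin{proof}
The averages are tight, have the required projections, and are invariant up to $2/n$ in norm. The integral of $\ell_1$ is lower semicontinuous.
\end{proof}

\begin{proposition}\label{pro:Existence}
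The set $\cJ_0$ is nonempty.
\end{proposition}

We will couple each walk with a Brownian motion, after blurring it. Let $N$ be a power of two. For $1\leq t\leq N$, let $\langle t\rangle$ be the largest power of two dividing $t$, and put $\langle0\rangle=0$. Take $x$ with law $\mu$ and independent standard Gaussian vectors $\xi_t$, and set
\[
W_t=\bar f_t(x)+\langle t\rangle^{1/4}\xi_t\qquad\text{for $0\leq t\leq N$}.
\]

\begin{lemma}\label{lem:Blur}
Let $n\leq N$ be a power of two, $J=N/n$, and $\Delta_j=W_{(j+1)n}-W_{jn}$ for $0\leq j<J$. Then $\sum_j\E|\Delta_j|^2\leq CJn$ and $D(\Delta\,\|\,\phi_{\sqrt n}^J)\leq CJn^{-c}$.
\end{lemma}

\begin{proof}
Put $X=\bar f_n+n^{1/4}\xi_1$. Since $\sum_{j\leq J}\langle jn\rangle^{1/2}\leq\sum_{i\geq0}2^{-i}J(2^in)^{1/2}\leq4J\sqrt n$, we have
\begin{equation}\label{eqn:SecondMoment}
\sum_j\bigl(\E|\Delta_j|^2-\E|X|^2\bigr)\leq8dJ\sqrt n .
\end{equation}
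This gives the first claim.

The variables $\Delta_0,\dots,\Delta_{j-1}$ are determined by $(x_t)_{t\leq jn}$ and $(\xi_t)_{t\leq jn}$. Given these data, $\Delta_j$ is a translate of the sum of $\bar f_n(\sigma^{jn}x)$ and an independent Gaussian vector of variance at least $\sqrt n$ in each coordinate. Conditioning lowers entropy, and adding independent noise raises it. Hence $\Ent(\Delta)\geq J\Ent(X\mid x^-)$. By Proposition \ref{pro:Limit}(\ref{itm:Coarse}),
\[
\Ent(X\mid x^-)\geq-\E\log\phi_{\sqrt n}(X)-\E\log\bigl(1+Cn^{-1/2}e^{|X|^2/2n}\bigr).
\]
The last logarithm is at most $Cn^{-1/4}$ if $|X|^2\leq\frac12n\log n$, and is always at most $C+|X|^2/2n$. So its expectation is at most $Cn^{-c}$, by Proposition \ref{pro:Limit}(\ref{itm:Tails}). Therefore
\[
D(\Delta\,\|\,\phi_{\sqrt n}^J)=-\Ent(\Delta)-\sum_j\E\log\phi_{\sqrt n}(\Delta_j)\leq CJn^{-c}+\sum_j\frac{\E|\Delta_j|^2-\E|X|^2}{2n},
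\]
and \eqref{eqn:SecondMoment} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:Existence}]
For random paths $p,p':\{0,\dots,N\}\to\R^d$, let $\mathcal D(p,p')$ be the infimum of $\frac1N\sum_{t<N}\E\,\ell_1(p_t-p'_t)$ over all couplings. It satisfies the triangle inequality, since couplings can be glued. For a power of two $n\leq N$, let $W^{[n]}$ agree with $W$ at the multiples of $n$ and be filled in between by conditionally independent Brownian bridges. We have $W^{[1]}=W$ and
\[
\mathcal D((\bar f_t)_t,W^{[1]})\leq\sum_{i\geq0}2^{-i}\,\E\,\ell_1(2^{i/4}\xi_1)\leq C .
\]

Let $n<N$, and use the notation of Lemma \ref{lem:Blur}. Apply Lemma \ref{lem:Marton} to the $J/2$ pairs $(\Delta_{2j}+\Delta_{2j+1},\Delta_{2j})$, with $\pi$ the law of the corresponding pair for Brownian motion. We obtain variables $\Delta_{2j}^*$ for which the average over $j$ of $\PP(\Delta^*_{2j}\neq\Delta_{2j})$ is at most $Cn^{-c}$. Keep the values of $W$ at the multiples of $2n$, replace $W_{(2j+1)n}$ by $W_{2jn}+\Delta_{2j}^*$, and fill in using the same centered bridges as for $W^{[n]}$. The resulting path has the law of $W^{[2n]}$. On $[2jn,(2j+2)n]$ it differs from $W^{[n]}$ by at most $|\Delta_{2j}-\Delta_{2j}^*|$, a quantity whose second moment is at most $Cn$ on average over $j$. Since $\ell_1(u)\leq\log(1+\sqrt n)+|u|/\sqrt n$, the Cauchy--Schwarz inequality gives
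\[
\mathcal D(W^{[n]},W^{[2n]})\leq Cn^{-c}.
\]
The same argument with $J=1$ and $E_1$ a point gives $\mathcal D(W^{[N]},B)\leq CN^{-c}$, where $B$ is a standard Brownian motion.

Summing over the powers of two, we get $\mathcal D((\bar f_t)_t,B)\leq C$ uniformly in $N$. The same holds for $\bX'$. So $x$ and $y$ can be coupled with $\frac1N\sum_{t<N}\E\,\ell_1(\bar f_t(x)-\bar f'_t(y))\leq C$. Since $M$ is compact, Lemma \ref{lem:Averaging} applies to $(x,y,e)$.
\end{proof}

\section{Approximation by codings}\label{sec:Codings}
We now assume also that $\bX$ and $\bX'$ have the same entropy $\sh$. Put $\dist_1=\min(1,\dist)$. Theorem \ref{thm:Walks} will follow from the next proposition.

\begin{proposition}\label{pro:Density}
Let $\lambda\in\cJ_0$, let $\eps\in(0,\frac12)$, and let $\mathcal U$ be a finite set of $1$-Lipschitz functions $\cY\to[-1,1]$. There are $\lambda^*\in\cJ_0$ and a measurable map $\Theta:\Sigma\to\cY$ such that
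\[
\int\dist_1(\omega,\Theta(x))\,d\lambda^*(\omega)\leq7\sqrt\eps,\qquad|\lambda^*(u)-\lambda(u)|\leq15\sqrt\eps\quad\text{for all $u\in\mathcal U$},
\]
where $x$ denotes the first coordinate of $\omega$.
\end{proposition}

Fix $\lambda$, $\eps$ and $\mathcal U$. The construction depends on a large integer $m$, and $o(1)$ refers to $m\to\infty$. Put
\[
\rho=m^{1/4},\qquad L=\lfloor m^{3/4}\rfloor,\qquad k=m-L,\qquad k'=k-\lfloor m^{2/3}\rfloor .
\]
Both $\rho$ and $\sqrt{k-k'}$ are $o(\sqrt L)$, while $k-k'$ is much larger than $\sqrt m$.

\subsection{Codes}
For each word $a$ of length $k$ in $\Sigma$, let $s(a)$ be the value of $\bar f_k$ at some point with $x_1\cdots x_k=a$. Another choice of point changes it by at most $C$. Define $s'(w)$ in the same way for words $w$ of length $k'$ in $\Sigma'$.

\begin{definition}[Code]
A \emph{code} on $\bX$ assigns to each word $a$ of length $k$ in $\Sigma$ a word $w(a)$ of length $k'$ in $\Sigma'$ and an element $\gamma(a)\in H$. Put $\delta(a)=s(a)+\bar\gamma(a)-s'(w(a))$. The \emph{cost} of the code is
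\[
\sum_a\mu(a)\log\frac{w_*\mu(w(a))}{\mu'(w(a))}+\sum_a\mu(a)\,\ell_\rho(\gamma(a))+\sum_a\mu(a)\,\ell_{\sqrt L}(\delta(a)).
\]
\end{definition}

The three sums are nonnegative, the first being $D(w_*\mu\,\|\,\mu')$. The definition also makes sense with $\bX'$ in the role of $\bX$. The \emph{truncation code} on $\bX'$ sends a word to its last $k'$ letters and has $\gamma=e$. Its cost is $o(1)$: the first two sums vanish, and $\delta=\bar f'_{k-k'}+O(1)$ is $o(\sqrt L)$ in mean.

On $\bX$ we use a random code, as in Wyner's soft covering lemma \cite{Wyn75}.

\begin{lemma}\label{lem:Code}
One can choose points $\omega^a=(x^a,y^a,g^a)\in\cY$ with $x^a_1\cdots x^a_k=a$ such that the code
\[
w(a)=y^a_{k-k'+1}\cdots y^a_k,\qquad\gamma(a)=g^a_k
\]
has cost $o(1)$, and such that for each $u\in\mathcal U$ the averages $\hat u(a)=\frac1k\sum_{i=1}^ku(S^i\omega^a)$ satisfy $\sum_a\mu(a)\hat u(a)=\lambda(u)+o(1)$.
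\end{lemma}

\begin{proof}
Sample the $\omega^a$ independently, each from $\lambda$ conditioned on $x_1\cdots x_k=a$. The sum $\sum_a\mu(a)\hat u(a)$ has mean $\lambda(u)$ and variance at most $\sum_a\mu(a)^2=o(1)$. It therefore suffices to show that the expected cost is $o(1)$.

Given $\omega^a$, the expectation of $w_*\mu(w(a))$ is at most $\mu(a)+\mu'(w(a))$. By Jensen's inequality, the first sum has expectation at most
\[
\int\log\Bigl(1+\frac{\mu(x_1\cdots x_k)}{\mu'(y_{k-k'+1}\cdots y_k)}\Bigr)\,d\lambda .
\]
The ratio is always at most $e^{Cm}$. By Proposition \ref{pro:Limit}(\ref{itm:Tails}) and the equality of the entropies, it is at most $e^{-\sh(k-k')/2}$ outside a set of measure $Ce^{-cm^{1/3}}$. So the integral is $o(1)$.

The second sum has expectation $\int\ell_\rho(g)\,d\lambda$, which is $o(1)$ by dominated convergence. For the third, note that $\delta(a)=\bar g^a_0+\bar f'_{k-k'}(y^a)+O(1)$, and use dominated convergence and $k-k'=o(L)$.
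\end{proof}

\subsection{Noisy observations}
Let $\chi$ be the probability density on $\R^d$ proportional to $(1+|u|)^{-d-1}$, and put $q=(1-\eps)\phi+\eps\chi$. For $u,v\in\R^d$ we have
\begin{equation}\label{eqn:Shifts}
\Bigl|\log\frac{\chi_\rho(u+v)}{\chi_\rho(u)}\Bigr|\leq(d+1)\ell_\rho(v),\qquad\Bigl|\log\frac{q(u+v)}{q(u)}\Bigr|\leq C_\eps\,\ell_1(v).
\end{equation}
The second bound holds because $\log q$ is Lipschitz and $\eps\chi\leq q\leq C\chi$. Fix a continuous probability density $\beta$ on $H$ supported in $\{|g|\leq\eps\}$.

A \emph{grid} is a sequence of integers $t_0<\dots<t_J$ whose gaps are $m$ or $m+1$. Fix a grid and a code on $\bX$. A \emph{configuration} consists of $x\in\Sigma$, $\theta\in M$, vectors $O_0,\dots,O_J\in\R^d$ and elements $\zeta_0,\dots,\zeta_{J-1}\in H$. Let $\PP$ be the law under which all of these are independent, $x$ has law $\mu$, $\theta$ is Haar distributed, each $O_j$ has density $\chi_\rho$, and each $\zeta_j$ has density $\beta$. A configuration determines a path $(p_t)_{t\in\Z}$ in $H$ and noisy observations $W_j\in\R^d$ of this path:
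\[
p_{t_0}=(O_0,\theta),\qquad p_{t+1}=p_tf(\sigma^tx),\qquad W_j=\bar p_{t_j}-O_j .
\]
Note that $W_0=0$. For $0\leq j<J$ put $a_j=x_{t_{j+1}-k+1}\cdots x_{t_{j+1}}$ and
\[
\Delta_j=W_{j+1}-W_j,\qquad U_j=W_j^{-1}p_{t_{j+1}}\gamma(a_j)\zeta_j,\qquad V_j=(w(a_j),U_j).
\]
We compare $Z=(\Delta_j,V_j)_j$ with independent samples from the probability measure
\[
\pi(d\Delta,w,dU)=\mu'(w)\;q_{\sqrt L}\bigl(\bar U-s'(w)\bigr)\;\chi_\rho(\bar U-\Delta)\,d\Delta\,dU .
\]
This measure depends neither on $\bX$ nor on the code.

\begin{lemma}\label{lem:Key}
Suppose that the code has cost $o(1)$. Then there is a bounded function $\Upsilon$ on $\Sigma$ with $\mu(\Upsilon)=o(1)$ such that, for every grid and every law $\QQ$ on configurations,
\[
D(Z_*\QQ\,\|\,\pi^J)\leq D(\QQ\,\|\,\PP)+\sum_{j<J}\E_\QQ\bigl[2\eps+\Upsilon(\sigma^{t_{j+1}}x)+C_\eps\,\ell_{\sqrt L}(O_j)\bigr].
\]
The same statement holds for codes on $\bX'$, with the same measure $\pi$.
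\end{lemma}

\begin{proof}
We may assume that the right hand side is finite, and we apply Lemma \ref{lem:Domination}. Put $r_j=t_{j+1}-m\in\{t_j,t_j+1\}$. For $j<J$, let $\cF_j$ be generated by $(x_t)_{t\leq r_j}$, $\theta$, $(O_i)_{i\leq j}$ and $(\zeta_i)_{i<j}$, and let $\cF_J$ be the full $\sigma$-algebra. Then $Z_j$ is $\cF_{j+1}$-measurable. The element $P_j=W_j^{-1}p_{r_j}$ is $\cF_j$-measurable, and $|\bar P_j|\leq|O_j|+C$. We estimate the law of $Z_j$ given $\cF_j$ under $\PP$.

First, $\bar U_j-\Delta_j=O_{j+1}+\bar\gamma(a_j)+\bar\zeta_j$, and $O_{j+1}$ is independent of $(\cF_j,a_j,U_j)$. By \eqref{eqn:Shifts}, the density of $\Delta_j$ given $(\cF_j,a_j,U_j)$ is at most
\begin{equation}\label{eqn:DensityDelta}
\chi_\rho(\bar U_j-\Delta)\,e^{Y_j'},\qquad\text{where }Y_j'=(d+1)\bigl(\ell_\rho(\gamma(a_j))+\rho^{-1}\bigr).
\end{equation}

Next we consider $(a_j,U_j)$. If $x^-=z$ and $x_1\cdots x_k=a$, write
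\[
f_k(x)\gamma(a)=\bigl(s(a)+\bar\gamma(a)\bigr)\,F_a(z),
\]
where the first factor on the right lies in the central subgroup $\R^d$. The functions $F_a$ are uniformly bounded and uniformly H\"older, by bi-invariance of the metric. Hence the functions
\[
\Psi_a(z,g)=\frac{\mu(a\mid z)}{\mu(a)}\,\beta\bigl((gF_a(z))^{-1}\bigr),
\]
taken to be zero when $a$ cannot follow $z$, belong to a family as in Proposition \ref{pro:Limit}(\ref{itm:Fine}) which is independent of $m$ and of the code. Each has integral one. Since $U_j=P_jf_L(\sigma^{r_j}x)f_k(\sigma^{r_j+L}x)\gamma(a_j)\zeta_j$, the joint density of $(a_j,U_j)$ given $\cF_j$, at the point $(a,U)$, equals
\[
\mu(a)\,\E\bigl[\Psi_a\bigl((\sigma^{r_j+L}x)^-,\;U^{-1}P_j\,(s(a)+\bar\gamma(a))\,f_L(\sigma^{r_j}x)\bigr)\bigm|\cF_j\bigr].
\]
So there are positive numbers $\kappa=o(1)$ for which this density is at most
\begin{equation}\label{eqn:DensityU}
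\mu(a)L^{-d/2}\bigl(\phi(u)+\kappa\bigr),\qquad\text{where }u=\frac{\bar U-\bar P_j-s(a)-\bar\gamma(a)}{\sqrt L}.
\end{equation}

Let $u_j$ be the value of $u$ at $(a_j,U_j)$, and put $v_j=(\bar P_j+\delta(a_j))/\sqrt L$. Then $\bar U_j-s'(w(a_j))=\sqrt L(u_j+v_j)$. Define the $\cF_{j+1}$-measurable variable
\[
Y_j=Y_j'+\log\frac{\phi(u_j)+\kappa}{q(u_j+v_j)}+\log\frac{w_*\mu(w(a_j))}{\mu'(w(a_j))}.
\]
Multiply \eqref{eqn:DensityDelta}, \eqref{eqn:DensityU} and $e^{-Y_j}$, and sum over the words $a$ with $w(a)=w$. The result is at most the density of $\pi$. So the hypothesis of Lemma \ref{lem:Domination} holds.

For fixed $m$ the variable $Y_j$ is bounded below, and it remains to bound it above. By \eqref{eqn:Shifts} and the definition of $q$,
\[
\log\frac{\phi(u)+\kappa}{q(u+v)}\leq\log\Bigl(\frac1{1-\eps}+\frac{\kappa}{\eps\chi(u)}\Bigr)+C_\eps\ell_1(v)\leq2\eps+C_\eps\kappa(1+|u|)^{d+1}+C_\eps\ell_1(v).
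\]
Moreover, $\sqrt L|u_j|\leq|\bar f_L(\sigma^{r_j}x)|+C$ and $\ell_1(v_j)\leq\ell_{\sqrt L}(O_j)+\ell_{\sqrt L}(\delta(a_j))+C/\sqrt L$. Hence $Y_j\leq2\eps+\Upsilon(\sigma^{t_{j+1}}x)+C_\eps\ell_{\sqrt L}(O_j)$, where, with $a=x_{-k+1}\cdots x_0$,
\begin{align*}
\Upsilon(x)={}&\log\frac{w_*\mu(w(a))}{\mu'(w(a))}+C_\eps\bigl(\ell_\rho(\gamma(a))+\ell_{\sqrt L}(\delta(a))+\rho^{-1}\bigr)\\
&+C_\eps\kappa\bigl(1+|\bar f_L(\sigma^{-m}x)|/\sqrt L\bigr)^{d+1}.
\end{align*}
The bound on the cost and Proposition \ref{pro:Limit}(\ref{itm:Tails}) give $\mu(\Upsilon)=o(1)$. The argument applies equally with $\bX'$ in place of $\bX$.
\end{proof}

\subsection{Recoupling}
\begin{proof}[Proof of Proposition \ref{pro:Density}]
We use the code of Lemma \ref{lem:Code} on $\bX$ and the truncation code on $\bX'$. Objects attached to the latter carry a prime.

\emph{Step 1: a grid determined by $x$.} Let $N\geq m^2$, and take a subset of $\Sigma$ of positive measure whose return times are at least $N$. Cut each interval between consecutive visits into pieces of lengths $m$ and $m+1$, by a rule which depends only on its length. The cutting points are the visits to a measurable set $E\subset\Sigma$ whose return times are $m$ or $m+1$. The process $(1_E(\sigma^tx))_t$ is a factor of a binary process in which ones have frequency at most $1/N$. We choose $N$ so large that its entropy is less than $\eps/m$.

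We may replace $E$ by $\sigma^{-t}E$ without affecting these properties. Since $\mu$ is mixing, every $u\in L^1(\lambda)$ satisfies $\lambda(u\mid x\in\sigma^{-t}E)\to\lambda(u)$ as $t\to\infty$; to see this, first condition $u$ on $x$. So we may assume that conditioning on $x\in E$ changes the $\lambda$-mean of each of the finitely many functions
\begin{equation}\label{eqn:Functions}
\Upsilon(x),\qquad\Upsilon'(y),\qquad\ell_\rho(g),\qquad\hat u(x_{-k+1}\cdots x_0)\quad(u\in\mathcal U)
\end{equation}
by at most $1/m$.

\emph{Step 2: common observations.} Let $n$ be much larger than $m$. Sample $\omega=(x,y,g)$ from $\lambda$, and let $\cT=\{t_0<\dots<t_J\}$ be the grid of times $t\in[0,n]$ with $\sigma^tx\in E$. Then $J\leq n/m$, and $\Ent(\cT)\leq\eps n/m$ for large $n$. Independently, sample $\theta$, $O_j$, $\zeta_j$ and $\zeta'_j$ with the laws prescribed by $\PP$ and $\PP'$. Define the remaining part of a configuration for $\bX'$ by
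\[
O_j'=O_j+\bar g_{t_j},\qquad(O_0',\theta')=(O_0,\theta)\,g_{t_0}.
\]
Its path is $p'_t=p_tg_t$, and its observations are $W'_j=W_j$. Thus $\Delta'=\Delta$.

Let $\QQ_\cT$ and $\QQ'_\cT$ be the laws of the two configurations given $\cT$. The mutual information between $\cT$ and either of $x$ and $y$ is at most $\Ent(\cT)$. Given $\omega$, the variables $\theta'$, $O'_j$, $\zeta'_j$ are independent, and they have the laws prescribed by $\PP'$ except that $O_j'$ is translated by $\bar g_{t_j}$. The chain rule, the convexity of relative entropy and \eqref{eqn:Shifts} give
\[
\E D(\QQ_\cT\,\|\,\PP)\leq\Ent(\cT),\qquad\E D(\QQ'_\cT\,\|\,\PP')\leq\Ent(\cT)+(d+1)\,\E\sum_{t\in\cT}\ell_\rho(g_t).
\]

For $u\in L^1(\lambda)$ we have $\E\sum_{t\in\cT}u(S^t\omega)=(n+1)\mu(E)\,\lambda(u\mid x\in E)$, where $\mu(E)\leq1/m$. For the first three functions in \eqref{eqn:Functions}, the conditional mean is $o(1)$. Also, $\E\,\ell_{\sqrt L}(O_j)=o(1)$ because $\rho=o(\sqrt L)$, and $\ell_{\sqrt L}(O_j')\leq\ell_{\sqrt L}(O_j)+\ell_\rho(g_{t_j})$. By Lemma \ref{lem:Key}, both $\E D(Z_*\QQ_\cT\,\|\,\pi^J)$ and $\E D(Z'_*\QQ'_\cT\,\|\,\pi^J)$ are at most $(3\eps+o(1))n/m$ plus a boundary term bounded in $n$. So, for $m$ large and then for all large $n$, both are at most $4\eps n/m$.

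\emph{Step 3: a new coupling.} Given $\cT$, apply Lemma \ref{lem:Marton} to $Z$ and to $Z'$. The triple $(\cT,\Delta,V^*)$ has the same law in the two cases, so we can glue the two couplings along it. We obtain a new coupling of the two configurations, in which each has the same joint law with $\cT$ as before, $\Delta=\Delta'$, and
\begin{equation}\label{eqn:Mismatch}
\E\,\#\{j:V_j\neq V_j'\}\leq2\sqrt{\frac12\cdot\frac nm\cdot\frac{4\eps n}m}\leq3\sqrt\eps\,\frac nm .
\end{equation}
From now on we work with this coupling. The laws of $x$ and $y$ are still exactly $\mu$ and $\mu'$, the grid $\cT$ is still the set of visits of $x$ to $E$, and $W_j=W'_j$ for all $j$.

Put $g_t^*=p_t^{-1}p_t'$ and $\omega^*=(x,y,g_0^*)$. Then $S^t\omega^*=(\sigma^tx,\sigma^ty,g_t^*)$. Since $\bar g^*_{t_j}=O_j'-O_j$, we have $|g_t^*|\leq|O_j|+|O_j'|+Cm$ whenever $|t-t_j|\leq m+1$. Hence, for fixed $m$, the averages $\frac1n\sum_{t<n}\E\,\ell_1(g_t^*)$ are bounded in $n$. Let $\lambda^*\in\cJ_0$ be a limit point given by Lemma \ref{lem:Averaging}.

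\emph{Step 4: decoding.} For $x\in\Sigma$, let $l\geq0$ be the first time with $\sigma^lx\in E$. If $l<k$, put $\Theta(x)=S^{k-l}\omega^a$, where $a=x_{l-k+1}\cdots x_l$. Otherwise let $\Theta(x)$ be a fixed point of the space $\cY$, chosen once and for all. Since $k\mu(E)=1-o(1)$, Lemma \ref{lem:Code} and the choice of $E$ give
\begin{equation}\label{eqn:Statistics}
\int u(\Theta(x))\,d\mu(x)=\lambda(u)+o(1)\qquad\text{for all $u\in\mathcal U$}.
\end{equation}

Suppose that $V_j=V_j'$, and write $a=a_j$. The $k'$ letters of $x$ and of $y$ ending at time $t_{j+1}$ then agree with the $k'$ letters of $x^a$ and of $y^a$ ending at time $k$. Moreover, $U_j=U_j'$ means that $g^*_{t_{j+1}}=g^a_k\zeta_j(\zeta'_j)^{-1}$, which is within $2\eps$ of $g_k^a$. Let $t=t_{j+1}-k+i$ with $k-k'+\sqrt m\leq i\leq k-\sqrt m$. We have
\[
g^*_t=f_{k-i}(\sigma^tx)\,g^*_{t_{j+1}}\,f'_{k-i}(\sigma^ty)^{-1},\qquad g^a_i=f_{k-i}(\sigma^ix^a)\,g^a_k\,f'_{k-i}(\sigma^iy^a)^{-1}.
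\]
The functions $f$ and $f'$ are H\"older and depend only on coordinates of index at most one, and the metric is bi-invariant. Hence $\dist(g_t^*,g_i^a)\leq2\eps+Ce^{-c\sqrt m}$. As $\Theta(\sigma^tx)=S^i\omega^a$, it follows for large $m$ that $\dist(S^t\omega^*,\Theta(\sigma^tx))\leq3\eps$.

These times $t$ fill all but $o(m)$ of the block $(t_j,t_{j+1}]$. Together with \eqref{eqn:Mismatch}, this gives, for large $m$,
\[
\limsup_{n\to\infty}\frac1n\sum_{t<n}\E\dist_1\bigl(S^t\omega^*,\Theta(\sigma^tx)\bigr)\leq3\eps+3\sqrt\eps+o(1)\leq7\sqrt\eps .
\]
The bound passes to $\lambda^*$, because all the measures involved project to $\mu$ and $\Theta$ is a limit in $\mu$-measure of continuous maps. This is the first assertion. The second follows from it, from \eqref{eqn:Statistics}, and from $|u(\omega)-u(\omega')|\leq2\dist_1(\omega,\omega')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Walks}]
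Isomorphic walks have the same entropy. They have the same drift and covariance by the ergodic theorem and the central limit theorem, since $\bar g\circ\sigma^n-\bar g$ is a tight sequence.

Conversely, suppose that the three invariants agree. After applying Sinai's lemma, subtracting the common drift and making a common linear change of coordinates, both walks are normalized. Let $\cJ$ be the weak closure of $\cJ_0$ in the space of probability measures on $\cY$. It is completely metrizable, and it is nonempty by Proposition \ref{pro:Existence}. Its elements are $S$-invariant and project to $\mu$ and $\mu'$.

For $i\geq1$, consider the set of $\lambda\in\cJ$ such that $\int\dist_1(\omega,\Theta(x))\,d\lambda<1/i$ for some continuous $\Theta:\Sigma\to\cY$. It is open. It is dense by Proposition \ref{pro:Density}, since measurable maps can be approximated in measure by continuous ones. So for a residual set of $\lambda$, the point $(x,y,g)$ is almost surely a function of $x$. The map $(x,y,g)\mapsto(y,x,g^{-1})$ exchanges the roles of the two walks. Hence for a residual set of $\lambda$ the point is also a function of $y$.

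For $\lambda$ in both sets, we have $y=\Phi(x)$ and $g=g(x)$ with $\Phi$ invertible and measure preserving. Invariance under $S$ says that $\Phi$ commutes with the shifts and that $g(\sigma x)=f(x)^{-1}g(x)f'(\Phi x)$.
\end{proof}

\section{Mackey actions}\label{sec:Mackey}
Let $\bX=(\Sigma,\mu,f)$ be a Gibbs walk with nonzero drift, and let $\vartheta$ be the $M$-component of $f$. The map $(x,p)\mapsto(\sigma x,f(x)^{-1}p)$ preserves the product of $\mu$ and Haar measure on $\Sigma\times H$. By the ergodic theorem, it has a measurable fundamental domain up to a null set. Let $\Omega_\bX$ be the quotient measure space, with points $[x,p]$. The action of $H$ on $\Omega_\bX$ by right translations is the \emph{Mackey action} of $\bX$. An isomorphism $(\Phi,g)$ of walks induces the isomorphism $[x,p]\mapsto[\Phi x,g(x)^{-1}p]$ of Mackey actions.

We measure drift and transverse covariance per unit of entropy:
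\[
\sv=\sfb/\sh,\qquad\sQ=(\sC/\sh)|_{\sv^\perp},\qquad\text{where }\sv^\perp=\{\xi\in(\R^d)^*:\xi(\sv)=0\}.
\]
Call $\bX$ \emph{nondegenerate} if the map $(x,\theta)\mapsto(\sigma x,\theta\vartheta(x))$ is topologically transitive on $\Sigma\times M$, and the elements $f_n(x)$ with $\sigma^nx=x$ generate a dense subgroup of $H$.

\begin{theorem}\label{thm:Mackey}
For $i=1,2$, let $\bX_i$ be a nondegenerate Gibbs walk in $\R^d\times M_i$ with nonzero drift. Then $\sQ_i$ is positive definite, and the $\R^d$-action on $\Omega_{\bX_i}$ is isomorphic to the one on $\Omega_{\bX_i}/M_i$. The $\R^d$-actions on $\Omega_{\bX_1}$ and $\Omega_{\bX_2}$ are isomorphic if and only if $\sv_1=\pm\sv_2$ and $\sQ_1=\sQ_2$. If this holds and $M_1=M_2=M$, then the full actions of $\R^d\times M$ are isomorphic.
\end{theorem}

\subsection{Towers}
Let $n:\Sigma\to\Z_{\geq1}$ be locally constant, with mean $\bar n$. The \emph{tower} of height $n$ is the space $\{(x,i):0\leq i<n(x)\}$ with the usual tower map and invariant probability measure. We give it the cocycle which equals $f(x)$ at $(x,n(x)-1)$ and $e$ elsewhere.

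The tower is conjugate to a transitive subshift of finite type. Its measure is the equilibrium state of the potential obtained by placing on the top level a potential for $\mu$ of pressure zero. It is mixing if the sums of $n$ over two periodic orbits differ by one, and it is then a Gibbs walk. Its Mackey action is that of $\bX$. By Abramov's formula and the invariance principle, it has
\begin{equation}\label{eqn:Tower}
\text{entropy }\frac{\sh}{\bar n},\qquad\text{drift }\frac{\sfb}{\bar n},\qquad\text{covariance }\frac1{\bar n}\,\sC\Bigl[\bar f-\frac n{\bar n}\sfb\Bigr],
\end{equation}
where $\sC[\,\cdot\,]$ is the covariance of the indicated cocycle over $\Sigma$. In particular, $\sv$ and $\sQ$ are unchanged. Restricted to the bottom level, equation \eqref{eqn:Aperiodic} for the tower becomes
\begin{equation}\label{eqn:TowerAperiodic}
\varpi(f(x))F(\sigma x)=\alpha^{n(x)}F(x).
\end{equation}

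\begin{lemma}\label{lem:AperiodicTower}
Every nondegenerate Gibbs walk has a mixing aperiodic tower.
\end{lemma}

\begin{proof}
Let $\mathfrak z$ be the Lie algebra of the abelian group $H/\overline{[H,H]}$. Since $\Sigma$ is totally disconnected, the image of $f$ in this group can be written as $f^0\exp(\tilde f)$, with $f^0$ locally constant and $\tilde f:\Sigma\to\mathfrak z$ continuous. Let $V\subset\mathfrak z^*$ be the subspace of forms $\xi$ such that $\xi(\tilde f)$ is continuously cohomologous to a locally constant function. As $V$ has a finite basis, there is $l$ with the following property. The product of $f^0$ over a periodic orbit, and the sums of $\xi(\tilde f)$ over it for $\xi\in V$, depend only on how often each word of length $l$ occurs in the orbit.

The number of periodic orbits of a given least period grows exponentially, while the number of possible word counts grows polynomially. So two distinct periodic orbits $o$ and $o'$ have the same least period and the same word counts. Let $n=1+1_E$, where $E$ is a cylinder containing exactly one point of $o$ and no point of $o'$. The sums of $n$ over $o$ and $o'$ differ by one, so the tower is mixing.

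Suppose that $F\neq0$ solves \eqref{eqn:TowerAperiodic} with $\varpi$ irreducible. Then $|F|$ is constant, say $|F|=1$. Since $\R^d$ acts by scalars, the line spanned by $\varpi(\theta)F(x)$ is invariant under $(x,\theta)\mapsto(\sigma x,\theta\vartheta(x))$. By transitivity this line is constant, so $\varpi$ is a character. Write $\varpi\circ\exp=e^{i\xi}$ and $F=e^{iu}$ with $u$ continuous. The continuous function $\xi(\tilde f)+u\circ\sigma-u$ is locally constant modulo $2\pi$, hence locally constant. Thus $\xi\in V$, and the products of $\varpi(f)$ over $o$ and over $o'$ agree. By \eqref{eqn:TowerAperiodic}, their ratio is $\alpha$. So $\alpha=1$, and then $\varpi(f_j(x))=1$ whenever $\sigma^jx=x$. By nondegeneracy, $\varpi$ is trivial.
\end{proof}

A \emph{Bernoulli walk} is a Gibbs walk over a full shift with a product measure, for which $f(x)$ depends only on $x_0$.

\begin{lemma}\label{lem:Model}
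Let $\bX_1$ and $\bX_2$ be aperiodic walks in $H$ with $\sv_1=\sv_2=\sv\neq0$ and $\sQ_1=\sQ_2$. Then there is a Bernoulli walk with two mixing aperiodic towers, the $i$th of which has the same entropy, drift and covariance as $\bX_i$. The letters of this walk have two independent components, one determining $\bar f$ and the other being $\vartheta$. The values of $\vartheta$ include $e$ and generate a dense subgroup of $M$.
\end{lemma}

\begin{proof}
Since $\sQ_1=\sQ_2$, there are centered, jointly Gaussian vectors $\Xi_1$ and $\Xi_2$ with covariances $\sC_1/\sh_1$ and $\sC_2/\sh_2$ which have the same image in $\R^d/\R\sv$ and are conditionally independent given this image. Write $\Xi_1-\Xi_2=\eta\sv$. The pair $(\Xi_1,\eta)$ is nondegenerate, because $\sC_1$ and $\sC_2$ are positive definite. Hence, for some $w\in\R^d$,
\[
\Xi_1=\eta w+\Xi,\qquad\Xi_2=\eta(w-\sv)+\Xi,
\]
where $\Var\eta>0$ and $\Xi$ is independent of $\eta$ with positive definite covariance.

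For large $N$, choose the following independent random variables, each with a number of values bounded independently of $N$.
\begin{itemize}
\item Positive integers $n_1$ and $n_2$ with $\E n_i=N/\sh_i$, each having two consecutive integers among its values, such that $\eta_N=\sh_2n_2-\sh_1n_1$ has variance $N\Var\eta$. To find them, start with variables of the right means taking three consecutive values. Then add to the second an independent symmetric variable with values $0$ and $\pm\lfloor N^{2/3}\rfloor$, whose probabilities are chosen to give the right variance.
\item A centered vector $\xi\in\R^d$ with the covariance of $\sqrt N\,\Xi$, such that the differences of its values generate a dense subgroup. A linear image of a fixed variable will do.
\item An element $\vartheta\in M$ whose values include $e$ and generate a dense subgroup.
\end{itemize}
Add one more independent variable with finitely many values so that the total entropy equals $N$. These variables together form a letter. Put
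\[
f=(\sh_1n_1\sv+\eta_Nw+\xi,\ \vartheta).
\]
This walk has entropy $N$ and drift $N\sv$. The vectors $\bar f-\sh_1n_1\sv=\eta_Nw+\xi$ and $\bar f-\sh_2n_2\sv=\eta_N(w-\sv)+\xi$ have the covariances of $\sqrt N\,\Xi_1$ and $\sqrt N\,\Xi_2$. By \eqref{eqn:Tower}, the tower of height $n_i$ has entropy $\sh_i$, drift $\sh_i\sv$ and covariance $\sC_i$. It is mixing, since $n_i$ takes consecutive values at two fixed points of the shift.

Let $F\neq0$ solve \eqref{eqn:TowerAperiodic} with $n=n_i$. Then $F(x)=B(x_0)F(\sigma x)$, where $B=\alpha^{-n_i}\varpi(f)$ is unitary. Iterating forward and using uniform continuity, we see that $F$ depends only on $(x_t)_{t\geq0}$. Iterating backward, we see that it depends only on $(x_t)_{t<0}$. So $F$ is a constant vector fixed by $B(x_0)$ for every letter $x_0$. Varying $\xi$ alone shows that $\R^d$ fixes $F$, and varying $\vartheta$ alone shows that $M$ fixes $F$. Thus $\varpi$ is trivial.
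\end{proof}

\subsection{Classification}
\begin{proof}[Proof of Theorem \ref{thm:Mackey}]
By Lemma \ref{lem:AperiodicTower}, we may replace both walks by aperiodic ones. In particular, $\sQ_i$ is positive definite.

Suppose first that $\sv_1=\pm\sv_2$, $\sQ_1=\sQ_2$ and $M_1=M_2$. Replacing $(\sigma,f)$ by $(\sigma^{-1},f_{-1})$ changes the sign of $\sv$ and preserves $\sQ$, aperiodicity and the Mackey action. So we may assume that $\sv_1=\sv_2$. By Theorem \ref{thm:Walks}, the two walks are isomorphic to the two towers of Lemma \ref{lem:Model}. Hence both Mackey actions are isomorphic to that of one Bernoulli walk.

Next we show that $\Omega_\bX\cong\Omega_\bX/M$ as $\R^d$-spaces. By the preceding paragraph, applied with $\bX_1=\bX_2=\bX$, we may take $\bX$ to be a Bernoulli walk as in Lemma \ref{lem:Model}. Write its base as $\Sigma_1\times\Sigma_2$, according to the two components of the letters. Then $\Omega_\bX$ is the quotient of $\Sigma_1\times\R^d\times(\Sigma_2\times M)$ by
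\[
(x,u,(y,\theta))\longmapsto\bigl(\sigma x,\;u-\bar f(x),\;(\sigma y,\vartheta(y)^{-1}\theta)\bigr).
\]
The transformation of $\Sigma_2\times M$ is mixing, because the convolution powers of the law of $\vartheta$ converge to Haar measure. Rudolph \cite{Rud78} proved that a weakly mixing isometric extension of a Bernoulli shift is Bernoulli. This extension has the same entropy as $\Sigma_2$, so it is isomorphic to $\Sigma_2$ \cite{Orn70}. Applying such an isomorphism to the last coordinate proves the claim. Since $\Omega_\bX/M$ is the Mackey action of $\bar f$, sufficiency for $M_1\neq M_2$ reduces to the case where both groups are trivial.

For necessity, we may likewise assume that $M_1$ and $M_2$ are trivial. Denote the two walks by $(\Sigma,\mu,f)$ and $(\Sigma',\mu',f')$, write $\R^d$ additively, and let $\Phi$ be an isomorphism of their Mackey actions. By equivariance and Fubini's theorem, there are measurable maps $y:\Sigma\to\Sigma'$ and $g:\Sigma\to\R^d$ with $\Phi[x,u]=[y(x),g(x)+u]$ almost everywhere. Since $\Phi$ preserves null sets, $y_*\mu\ll\mu'$. The relation $[\sigma^nx,u]=[x,u+f_n(x)]$ provides integers $k_n(x)$ with
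\begin{equation}\label{eqn:OrbitMap}
f_n(x)=f'_{k_n(x)}(y(x))+g(\sigma^nx)-g(x).
\end{equation}
The sequence $g\circ\sigma^n-g$ is tight and both drifts are nonzero. So the ergodic theorem shows that $k_n/n$ converges in probability to a constant $s\neq0$ with $\sfb_1=s\sfb_2$.

Apply a form $\xi\in\sv_1^\perp=\sv_2^\perp$ to \eqref{eqn:OrbitMap} and divide by $\sqrt n$. The invariance principle for $\xi(f')$ holds in both time directions \cite{DP84}, and it remains valid for absolutely continuous initial laws \cite{Zwe07}. So the right hand side converges in law to a centered Gaussian of variance $|s|\sC_2(\xi)$. Therefore $\sC_1=|s|\sC_2$ on $\sv_1^\perp$.

Finally, take a form $\xi$ with $\xi(\sfb_1)>0$. The $\ker\xi$-invariant subsets of $\Omega_{\bX_1}$ form a factor, which is the Mackey flow of the real cocycle $\xi(f)$. Since $\xi(f_n)\to+\infty$, the set $\{x:\xi(f_n(x))>0\text{ for all }n\geq1\}$ has positive measure. Inducing on it presents this flow as a special flow of finite measure. By the formulas of Kac and Abramov, its entropy is $\sh_1/\xi(\sfb_1)$. In the same way, the corresponding factor of $\Omega_{\bX_2}$ has entropy $\sh_2/|\xi(\sfb_2)|$. The map $\Phi$ identifies these two ergodic flows, so $\sh_1=|s|\sh_2$. The three identities give $\sv_1=\pm\sv_2$ and $\sQ_1=\sQ_2$.
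\end{proof}

\section{Weyl chamber flows}\label{sec:Weyl}
We return to the setting of the introduction. Let $\psi=D\psi_\Gamma(\sv)$ be the linear form tangent to $\psi_\Gamma$ at $\sv$. It satisfies $\psi(\sv)=1$ and is positive on $\mathcal L_\Gamma\setminus\{0\}$. We write $\Pr$ for topological pressure. The next proposition restates the coding of Chow--Sarkar in our terms.

\begin{proposition}[\cite{CS23}]\label{pro:Coding}
There is a nondegenerate Gibbs walk $\bX=(\Sigma,\mu,(\sK,\vartheta))$ in $\LieA\times M_\Gamma$ with the following properties.
\begin{enumerate}
\item Its Mackey action is isomorphic to the action of $AM_\Gamma$ on $(\Omega_0,\mathsf m)$.
\item The function $\tau=\psi\circ\sK$ is positive, $\Pr(-\tau)=0$, and $\mu$ is the equilibrium state of $-\tau$.
\item The drift is $\mu(\tau)\sv$.
\item The shift $\Sigma$ is the coding by a Markov section of a flow whose closed orbits, counted with multiplicity, correspond to the nontrivial conjugacy classes of $\Gamma$. The sum of $\sK$ over a periodic orbit is the Jordan projection of the corresponding class.
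\end{enumerate}
\end{proposition}

\begin{proof}
The maps $\sK$ and $\vartheta$ are the first return vector map and the holonomy of \cite[Section 5]{CS23}. The equivariant measure preserving map $\Omega_\bX\to\Omega_0$ is given in \cite[Subsection 7.3]{CS23}. It is a map of principal $(\ker\psi\times M_\Gamma)$-bundles over the coding map of \cite[Subsection 4.4]{CS23}, which is bijective almost everywhere. This gives (1). Properties (2), (3) and (4) are Subsection 4.4, Proposition 7.5 and Lemma 6.6 of that paper. The periodic data generate a dense subgroup by \cite[Proposition 6.7]{CS23}. Since $A$ acts ergodically on $\Omega_0$, the skew product on $\Sigma\times M_\Gamma$ is ergodic for a measure of full support, and hence topologically transitive.
\end{proof}

By (2), the entropy of $\bX$ is $\sh=\mu(\tau)$. By (3), the vector $\sfb/\sh$ is therefore the given direction $\sv$. It remains to identify $\sQ$. We use the duality between pressure and the growth indicator, which goes back to Quint and Sambarino (see \cite{Sam15,Sam24}). Let $\sQ^{-1}$ be the quadratic form on $\LieA/\R\sv=(\sv^\perp)^*$ dual to $\sQ$.

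\begin{lemma}\label{lem:Hessian}
We have $D^2\psi_\Gamma(\sv)=-\sQ^{-1}$.
\end{lemma}

\begin{proof}
Let $\varphi\in\LieA^*$ be close to $\psi$, so that $\varphi$ is positive on $\mathcal L_\Gamma\setminus\{0\}$ and $\varphi\circ\sK>0$. Let $\delta_\varphi$ be the exponential growth rate of the conjugacy classes of $\Gamma$, ordered by the value of $\varphi$ on their Jordan projections. By Proposition \ref{pro:Coding}(4), $\delta_\varphi$ is the unique zero of $t\mapsto\Pr(-t\varphi\circ\sK)$. Some positive multiple of $\varphi$ is tangent to $\psi_\Gamma$, and tangent forms have growth rate one \cite[Theorem 3.3 and Subsection 4.4]{CS23}. So $\varphi$ is tangent to $\psi_\Gamma$ if and only if $\Pr(-\varphi\circ\sK)=0$.

The analytic function $\varphi\mapsto\Pr(-\varphi\circ\sK)$ has derivative $\xi\mapsto-\sh\,\xi(\sv)$ and Hessian $\sC$ at $\psi$ \cite[Propositions 4.10 and 4.11]{PP90}. Hence the tangent forms near $\psi$ are the forms $(1+t(\xi))\psi+\xi$ with $\xi\in\sv^\perp$ small, where $t(\xi)=\frac12\sQ(\xi)+O(|\xi|^3)$. All of them dominate $\psi_\Gamma$. For small $w\in\ker\psi$, one of them is $D\psi_\Gamma(\sv+w)$. Therefore
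\[
\psi_\Gamma(\sv+w)=1+\min_\xi\bigl(\xi(w)+t(\xi)\bigr)=1-\tfrac12\sQ^{-1}(w)+O(|w|^3).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Classification}]
Identify $\LieA_1$ with $\LieA_2$ by means of $\sT$, and apply Theorem \ref{thm:Mackey} to the two walks of Proposition \ref{pro:Coding}. By Lemma \ref{lem:Hessian}, the conditions $\sv_1=\pm\sv_2$ and $\sQ_1=\sQ_2$ are those in the statement. Assertions (1) and (2) are also contained in Theorem \ref{thm:Mackey}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Unique}]
The group $\mathrm{GL}_\rank(\R)$ acts transitively on the pairs formed by a nonzero vector $\sv$ and a positive definite quadratic form on $\sv^\perp$. So there is a linear isomorphism $\sT$ with $\sT\sv_1=\sv_2$ which satisfies the conditions of Theorem \ref{thm:Classification}. A random walk action is the Mackey action of a nondegenerate Bernoulli walk in $\R^\rank$ with nonzero drift. The last assertion therefore follows in the same way from Theorem \ref{thm:Mackey}.
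\end{proof}

\end{document}
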